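\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[top=1.1in,bottom=1.1in,left=0.9in,right=0.9in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathsf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|_r}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\pf}[1]{\noindent{\it Proof of #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Sharp uniform-in-time error bounds and mesh-independent mixing of a finite element scheme for the dynamical $\Phi^4_3$ model}
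\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study long-time approximations of the stochastic Allen--Cahn equation with space-time white noise in a smooth convex domain $D\subset\R^3$, that is, of the dynamical $\Phi^4_3$ model. The scheme combines linear finite elements on an arbitrary quasi-uniform mesh, linearly implicit Euler steps, and a local counterterm computed from the mesh. Its strong error in $H^{-1}$ is shown to be at most $C(h+\sqrt\tau)^{1/2-\delta}$ uniformly in time, for every $\delta>0$, and the exponent $1/2$ is optimal. We assume no contractivity, no smallness of the coupling and no relation between $\tau$ and $h$. We also prove that the scheme mixes in total variation at an exponential rate independent of the discretization. Its invariant measure and the finite element Gibbs measure converge to the $\Phi^4_3$ measure with the same order in the Wasserstein distance. The main step shows that a numerical trajectory is shadowed by an exact solution with a small extra force, to which the comparison principle applies.
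\end{abstract}

\section{Introduction}
The stochastic Allen--Cahn equation is the basic model of a scalar order parameter subject to thermal fluctuations. On a bounded domain $D$ it reads
\begin{equation}\label{spde}
\mathrm du=(-Au+\mu u-u^3)\dd t+\sigma\dd W,
\end{equation}
where $-A$ is the Dirichlet Laplacian. Thermal equilibrium corresponds to a cylindrical Wiener process $W$, and equilibrium quantities are computed by running a numerical scheme for a long time. One therefore needs error bounds that do not grow with time.

Bounds of this kind for equations with superlinear drift have been studied by many authors; see \cite{Br,CHS} and the recent papers \cite{CL,CLW,HOS}. Our starting point is the work of Qi and Wang \cite{QW}. They introduced linearly implicit tamed finite element schemes and obtained uniform-in-time strong and weak rates for every ratio of the step sizes. Their error bounds require a contractive drift, which for \eqref{spde} means that $\mu$ is below the first eigenvalue of $A$. This excludes the double-well regime. Moreover, all these works concern function-valued solutions, so that white noise is allowed in dimension one only.

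In dimension three, white noise makes the solution a distribution, and \eqref{spde} has to be renormalized. The result is the dynamical $\Phi^4_3$ model. On the torus it was constructed by Hairer \cite{H}, global bounds were proved in \cite{MW,MoW}, and synchronization by noise in \cite{GT}. Local solutions on a cube with boundary conditions were constructed in \cite{GH}. Periodic lattice approximations converge on bounded time intervals \cite{HMa,ZZ}. A log-Sobolev inequality uniform in the lattice spacing was proved in \cite{BD} by correlation inequalities. Finite elements on a general mesh have neither translation invariance, nor a comparison principle, nor such inequalities. Brower et al.\ \cite{QFE} observed that a finite element $\phi^4$ action needs counterterms that vary over the mesh. They conjectured that counterterms which repair the perturbation theory also give non-perturbative convergence.

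In this paper we carry out the long-time analysis for the three-dimensional white noise problem, for all $\mu\in\R$ and $\sigma>0$. Let $X^m$ be the numerical solution, $u$ the renormalized solution and $\eps=h+\sqrt\tau$. Theorem \ref{th:strong} gives
\[
c\,\eps^{1/2}\le\E\|X^m-u(t_m)\|_{H^{-1}}\le C\eps^{1/2-\delta}\qquad\text{for all }m\ge0 .
\]
Theorem \ref{th:mix} shows that the scheme has a unique invariant measure $\nu_{\tau,h}$, with
\[
\|\Law(X^m)-\nu_{\tau,h}\|_{TV}\le C\eps^{-1}(1+\|X^0\|_{L^\infty})e^{-ct_m},\qquad
c\,\eps^{1/2}\le\mathcal W_1(\nu_{\tau,h},\nu)\le C\eps^{1/2-\delta}.
\]
Here $\nu$ is the $\Phi^4_3$ measure, and $c,C$ are independent of $\tau$ and $h$. Corollary \ref{cor:gibbs} gives the convergence of the finite element Gibbs measures. This is a statement of the type conjectured in \cite{QFE}, for conforming elements in a flat domain. We know of no published long-time error rate for a discretization of the $\Phi^4_3$ model.

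The proof has three steps. First, following the strategy of \cite{QW}, we compare the discrete solution operator with the heat semigroup, so that a maximum principle can be used. This gives a priori bounds that lose only an arbitrarily small power of $\eps$. Second, we show that a numerical trajectory stays close to a solution of a regularized equation with an extra force of size almost $\eps^{1/2}$. Here we use local expansions and reconstruction, which come from \cite{H} (see also \cite{CZ,MoW}). Third, we trap this solution between two solutions with deterministic forces, whose laws are close by the Cameron--Martin theorem. Paying for an error with a change of measure is an idea from generalized couplings \cite{BKS,KS}. Turning closeness in law of ordered solutions into pathwise closeness, by means of a ``swap'' of the order, is due to \cite{BS,GT}. We need a swap that is uniform in the regularization, and obtain it by an induction over scales. The continuum model on $D$ is constructed along the way.

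The paper is organized as follows. Sections 2 and 3 describe the equation, the scheme and the results. Section 4 estimates the discrete heat kernel, and Section 5 collects analytic and stochastic estimates, whose proofs are in the Appendix. Section 6 contains the a priori bounds. Strong convergence is proved in Section 7 and mixing in Section 8.

\section{The SPDE and its renormalization}
\begin{assumption}\label{as:D}
The domain $D\subset\R^3$ is bounded and convex with smooth boundary, $\mu\in\R$ and $\sigma>0$. The process $W$ is a two-sided cylindrical Wiener process on $L^2(D)$.
\end{assumption}
We write $\xi=\dot W$. The symbol $\|\cdot\|$ always denotes a \emph{supremum} norm, and $\|v\|_{H^{-1}}=\|A^{-1/2}v\|_{L^2}$. The Wasserstein-1 distance on $H^{-1}$ is $\mathcal W_1$. Let $(\lambda_1,e_1)$ be the first eigenpair of $A$, with $e_1>0$. By Hopf's lemma, $e_1$ is comparable to the distance from $\partial D$. The heat kernel satisfies, up to the boundary \cite{EI},
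\begin{equation}\label{heat}
|\partial_t^j\partial_x^\alpha\partial_{x'}^{\beta}p_t(x,x')|\le Ct^{-(3+2j+|\alpha|+|\beta|)/2}e^{-c|x-x'|^2/t-ct}.
\end{equation}
Let $Kg(t)=\int_{-\infty}^te^{-(t-s)A}g(s)\dd s$. We identify operators with their kernels, and $z,y$ denote points of $\R\times\bar D$. Put $Z=\sigma K\xi$ and $Z_\ell=e^{-\ell^2A}Z$, and let $C_\ell(z,y)$ be the covariance of $Z_\ell$. With $z=(t,x)$, the usual one-loop and two-loop counterterms, computed with the Dirichlet kernels, are
\begin{equation}\label{counter}
c_\ell(x)=3C_\ell(z,z)-b_\ell(x),\qquad b_\ell(x)=18\int K(z,y)C_\ell(z,y)^2\dd y-\mu .
\end{equation}
The regularized equation is
\begin{equation}\label{reg}
\mathrm du_\ell=(-Au_\ell-u_\ell^3+c_\ell u_\ell)\dd t+\sigma e^{-\ell^2A}\dd W,\qquad u_\ell(0)=Z_\ell(0).
\end{equation}
The function $w_\ell=u_\ell-Z_\ell$ solves a classical reaction--diffusion equation. It exists for all times and obeys the comparison principle. The dynamical $\Phi^4_3$ model on $D$ is by definition the limit of $u_\ell$ as $\ell\to0$. Its existence is part of Theorem \ref{th:strong}.

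\section{The fully discrete scheme and the main results}
\begin{assumption}\label{as:mesh}
The meshes form a quasi-uniform family of tetrahedral partitions of convex polyhedra $D_h\subset D$. The boundary vertices lie on $\partial D$, and $D\setminus D_h$ is within distance $Ch^2$ of $\partial D$.
\end{assumption}
Let $V_h$ be the space of continuous piecewise linear functions that vanish outside $D_h$. Let $P_h$ be the $L^2$-projection onto $V_h$ and $-A_h$ the discrete Laplacian. For $\tau>0$ put
\[
t_m=m\tau,\qquad\eps=h+\sqrt\tau,\qquad E^n=(I+\tau A_h)^{-n}P_h,\qquad\Delta W_m=W(t_m)-W(t_{m-1}).
\]
The stationary solution $Z^m=\sigma\sum_{j\le m}E^{m-j+1}\Delta W_j$ of the linear scheme has covariance $Q=\sigma^2A_h^{-1}(2+\tau A_h)^{-1}P_h$. The discrete counterterm is
\begin{equation}\label{dcounter}
c_{\tau,h}(x)=\mu+3Q(x,x)-18\,\tau\sum_{n\ge1}\int_DE^n(x,x')\,(E^nQ)(x,x')^2\dd x'.
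\end{equation}
It is deterministic and is computed once. Let $F_{\tau,h}(v)$ be the function $-v^3+c_{\tau,h}v$, truncated pointwise to $[-\eps^{-7/4},\eps^{-7/4}]$. The scheme is
\begin{equation}\label{scheme}
X^m-X^{m-1}+\tau A_hX^m=\tau P_hF_{\tau,h}(X^{m-1})+\sigma P_h\Delta W_m .
\end{equation}

Assumptions \ref{as:D} and \ref{as:mesh} are in force from now on. In the following statements $\delta>0$ is arbitrary. The positive constants $c,C,\eps_0$ depend only on $D,\mu,\sigma,\delta$ and the constants of the mesh family, and $\ell,\eps\le\eps_0$.

\begin{theorem}\label{th:strong}
{\rm(i)} There is a $C(\bar D)$-valued process $w$ with $\sup_{t\ge0}\E\|w_\ell(t)-w(t)\|\le C\ell^{1/2-\delta}$. Put $u=Z+w$. There is a probability measure $\nu$ on $H^{-1}$ with $\mathcal W_1(\Law u(t),\nu)\le Ce^{-ct}$.

{\rm(ii)} If $X^0=Z^0$, then for all $m\ge0$
\begin{gather}
\E\|X^m-Z^m-w(t_m)\|\le C\eps^{1/2-\delta},\label{main1}\\
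c\,\eps^{1/2}\le\mathcal W_1(\Law X^m,\Law u(t_m))\le\E\|X^m-u(t_m)\|_{H^{-1}}\le C\eps^{1/2-\delta}.\label{main2}
\end{gather}

{\rm(iii)} If $X^0\in V_h$ is deterministic and $\|X^0\|\le\eps^{-5}$, then \eqref{main1} and \eqref{main2} hold for all $t_m\ge C|\log\eps|$.
\end{theorem}

\begin{theorem}\label{th:mix}
The scheme has a unique invariant measure $\nu_{\tau,h}$. For every $X^0\in V_h$ and $m\ge0$,
\[
\|\Law(X^m)-\nu_{\tau,h}\|_{TV}\le C\eps^{-1}(1+\|X^0\|)e^{-ct_m}.
\]
Moreover, $c\,\eps^{1/2}\le\mathcal W_1(\nu_{\tau,h},\nu)\le C\eps^{1/2-\delta}$.
\end{theorem}

\begin{corollary}\label{cor:gibbs}
Let $c_h=\lim_{\tau\to0}c_{\tau,h}$, and let $\nu_h$ be the probability measure on $V_h$ with density proportional to
\[
\exp\Big(-\frac2{\sigma^2}\int_D\big(\tfrac12|\nabla v|^2+\tfrac14v^4-\tfrac12c_hv^2\big)\dd x\Big).
\]
Then $\mathcal W_1(\nu_h,\nu)\le Ch^{1/2-\delta}$. The semidiscrete version $(\tau\to0)$ of \eqref{scheme} is reversible and has a spectral gap of at least $c$.
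\end{corollary}

\section{Error estimates for the discrete heat kernel}
We fix a small $\kappa>0$ and put $L=\eps^{-\kappa}$. We write $a\preceq b$, or $a=O(b)$, if $|a|\le L^Cb$ with an exponent $C$ that does not depend on $\kappa$. We take $\kappa$ so small that each of the finitely many factors $L^C$ below is at most $\eps^{-1/100}$. We then take $\eps$ so small that constants and powers of $|\log\eps|$ are absorbed by $L$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $C_N\eps^N$ for every $N$.

Balls are taken in the parabolic distance $|t-t'|^{1/2}+|x-x'|$. Let $d(z,y)$ be this distance plus $\eps$. A \emph{cell} is a ball of radius $\eps$. For $0<\alpha,\beta\le5$ with $\alpha+\beta>5$, integration over $\R\times D$ gives
\begin{equation}\label{conv}
\int d(z,y)^{-\alpha}d(y,z')^{-\beta}\dd y\preceq d(z,z')^{5-\alpha-\beta},\qquad\int d(z,y)^{-5}\dd y\preceq1 .
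\end{equation}
For a kernel $\Gamma$ we write $\Gamma\lhd\lambda d^{-\gamma}$ if $\eps^{-5}\int_B|\Gamma(z,\cdot)|\preceq\lambda d(z,y)^{-\gamma}$ for every cell $B$ with centre $y$. We write $\lhd_2$ if this holds for the quadratic mean on $B$.

We always compare two \emph{models}. Model 2 is \eqref{reg} with some $\ell\in[\eps,2\eps]$. Model 1 is either the scheme, or \eqref{reg} with $\ell=\eps$. Each model has a Green operator $K_i$ and a Gaussian field $Z_i=\sigma\widetilde K_i\xi$. For \eqref{reg}, $K_i=K$ and $\widetilde K_i=e^{-\ell^2A}K$. For the scheme, all quantities are extended as constants on $[t_m,t_{m+1})$, and
\[
K_1g(t)=\widetilde K_1g(t)=\sum_{j<m}E^{m-j}\int_{t_j}^{t_{j+1}}g(s)\dd s,\qquad t\in[t_m,t_{m+1}).
\]
In both cases the counterterms $c_i,b_i$ are given by \eqref{counter}, with $K_i$ and the covariance $C_i$ of $Z_i$. We put $R=K_1-K$. For any quantity $G$ attached to the models, $\D G=G_2-G_1$.

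\begin{lemma}\label{lem:kernel}
As operators on $L^\infty(D)$, for $t\ge0$ and $|t-t_n|\le\tau$,
\begin{equation}\label{semi}
\|E^n\|\le Ce^{-ct_n},\qquad\|E^n-e^{-tA}\|\preceq\eps^2(t+\eps^2)^{-1}.
\end{equation}
Moreover $K_i\lhd d^{-3}$, $R\lhd\eps^2d^{-5}$, $\widetilde K_i\lhd_2d^{-3}$ and $\D\widetilde K\lhd_2\eps^2d^{-5}$. Consequently $b_i\preceq1$, and pointwise
\begin{equation}\label{cov}
C_i\preceq d^{-1},\qquad\D C\preceq\eps^2d^{-3},\qquad\E[\D Z(z)\,\D Z(y)]\preceq\eps^4d(z,y)^{-5}.
\end{equation}
\end{lemma}

\pf{Lemma \ref{lem:kernel}}
\emph{Step 1: resolvents.} We use a weighted estimate of Combes--Thomas type; for the resulting maximum-norm bound see also \cite{BTW}. Let $|\arg\zeta|\le3\pi/4$, $S_\zeta=(\zeta+A_h)^{-1}P_h$, $\varrho^2=|\zeta|^{-1}+h^2$ and $v=S_\zeta g$. Put $\omega=e^{-\vartheta|\cdot-x|}$ with $\vartheta=c/\varrho$. Test the equation for $v$ with the nodal interpolant of $\omega^2\bar v$, and freeze $\omega$ on each element. By the inverse inequality, in $L^2$-norms,
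\[
|\zeta|\|\omega v\|_{L^2}^2+\|\omega\nabla v\|_{L^2}^2\le C\|\omega v\|_{L^2}\big(\vartheta h|\zeta|\|\omega v\|_{L^2}+\vartheta\|\omega\nabla v\|_{L^2}+\|\omega g\|_{L^2}\big).
\]
For small $c$ this yields $\|\omega v\|_{L^2}\le C|\zeta|^{-1}\|\omega g\|_{L^2}$. The discrete Sobolev inequality gives
\begin{equation}\label{sob}
\|v\|_{C^{1/2}}\le C\|\nabla v\|_{L^6}\le C\|A_hv\|_{L^2}\qquad(v\in V_h),
\end{equation}
and here $\|A_hv\|_{L^2}\le C|\zeta|^{-1}\varrho^{-2}\|g\|_{L^2}$. Let $g$ vanish on $B(x,a)$, and compare $v(x)$ with its mean over the ball of radius $\varrho e^{-\vartheta a/2}$. We obtain
\[
\|S_\zeta(x,\cdot)\|_{L^2(D\setminus B(x,a))}\le C|\zeta|^{-1}\varrho^{-3/2}e^{-ca/\varrho}.
\]
Summing over annuli shows $\|S_\zeta\|\le C/|\zeta|$ on $L^\infty$.

\emph{Step 2: decay.} For $n\ge1$, $E^n$ is the Cauchy integral of $(1-\tau\zeta)^{-n}S_\zeta$ along the boundary of $\{|\arg\zeta|\le3\pi/4,\ |\zeta|\ge1/(2t_n)\}$. With $\varrho_n^2=t_n+h^2$, Step 1 gives
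\begin{equation}\label{decay}
\|E^n(x,\cdot)\|_{L^2(D\setminus B(x,a))}\le C\varrho_n^{-3/2}e^{-ca/\varrho_n}.
\end{equation}
This and the exponential decay in $L^2$ prove the first bound in \eqref{semi}. The semigroup property gives $|E^n(x,x')|\le C\varrho_n^{-3}e^{-c|x-x'|/\varrho_n}$ for $n\ge2$.

\emph{Step 3: errors.} By Schatz and Wahlbin \cite{SW}, the $L^\infty(D_h)$-error of the Ritz projection is at most $C|\log h|$ times the error of best approximation. Together with $W^{2,p}$-regularity for large $p$, this gives $\|A^{-1}-A_h^{-1}P_h\|\le Ch^{2-\kappa}$ on $L^\infty$. The identity
\[
(\zeta+A)^{-1}-S_\zeta=(I-\zeta S_\zeta)(A^{-1}-A_h^{-1}P_h)(I-\zeta(\zeta+A)^{-1})
\]
and the Cauchy integral then show $\|E^n-(I+\tau A)^{-n}\|\le Ch^{2-\kappa}/t_n$ for $n\ge2$. Also $\|(I+\tau A)^{-n}-e^{-t_nA}\|\le C/n$ by analyticity \cite[Chapter 9]{T}. This proves \eqref{semi}.

By symmetry the same bound holds on $L^1$. For $t\ge10\eps^2$, splitting $E^n$ and $e^{-tA}$ into two halves gives $E^n(x,x')-p_t(x,x')\preceq\eps^2t^{-5/2}$. For $t\le1$, take the geometric mean of this bound and the decay bounds, with weights $1-\kappa$ and $\kappa$. Thus $R\preceq\eps^2d^{-5}$ pointwise at time lags $t\ge10\eps^2$. By \eqref{heat} the same holds for $e^{-\ell^2A}K-K$. For shorter lags, \eqref{decay} and \eqref{heat} bound the quadratic cell means of $\widetilde K_i$, and the cell means of $K$, by $C\eps^{-3}e^{-cd/\eps}$. This proves the kernel bounds. The Cauchy--Schwarz inequality on cells and \eqref{conv} give the remaining claims. $\square$

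\section{Analytic and stochastic estimates}
A \emph{scale} is a number $\rho=2^n\eps\le1/L$ with $n\ge0$. A \emph{test function at} $(z,\rho)$ is a function $\psi\in C^5(\R\times\bar D)$, supported within distance $C\rho$ of $z$, with $|\partial_t^j\partial_x^\alpha\psi|\le\rho^{-5-2j-|\alpha|}$ for $j+|\alpha|\le5$. It need not vanish on $\partial D$. By a partition of unity, the value of $C$ is immaterial. For bounded functions on $\R\times D$, $\alpha,s>0$ and a scale $r$, put
\begin{gather*}
[v]_\alpha=\sup_{z,y}\frac{|v(z)-v(y)|}{d(z,y)^\alpha},\qquad\|v\|_\alpha=\|v\|+[v]_\alpha,\qquad\|g\|_{-s}=\eps^s\|g\|+\sup_{\rho,\psi}\rho^s|\ip g\psi|,\\
\tn v=\|v\|+r[v]_1+r\|\nabla v\|,\qquad|g|_r=r\Big(\eps\|g\|+\sup_{\rho\le r,\,\psi}\rho|\ip g\psi|\Big).
\end{gather*}
We also use these norms on time intervals. Note that $|g|_r\le Cr^2\|g\|$, and $|g|_r\le Cr^{2-s}\|g\|_{-s}$ for $s\le1$. Let $\mathcal K_r$ be the operator $K$ with $A$ replaced by $A+r^{-2}$.

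\begin{lemma}\label{lem:calc}
\begin{enumerate}
\item[\rm(a)] Let $G$ and $G_z$, $z\in\R\times\bar D$, be functions with $|G-G_z|\le\lambda$ within distance $C\eps$ of $z$. Suppose $|\ip{G_z-G_{z'}}\psi|\le\lambda$ for $\psi$ at $(z,\rho)$ whenever $d(z,z')\le C\rho$. Then $\ip{G-G_z}\psi\preceq\lambda$ for $\psi$ at $(z,\rho)$. The hypotheses are needed only near the support of $\psi$.
\item[\rm(b)] For $s\in\{\frac12,1\}$ and $\psi$ at $(z,\rho)$, $\ip{g(v-v(z))}\psi\preceq\|g\|_{-s}[v]_s$. Moreover $\|gv\|_{-s}\preceq\|g\|_{-s}\|v\|_s$ and $|gv|_r\preceq|g|_r(\|v\|+r[v]_1)$.
\item[\rm(c)] If $s\le1$ and $\|g\|_{-s}\le1$ on a time interval $J$, then $\|\one_Jg\|_{-s}\preceq1$ on $\R$. Hence $g$ may be multiplied by any function of time of bounded variation.
\item[\rm(d)] We have $\tn{\mathcal K_rg}\preceq|g|_r$ and $\|Kg\|\preceq\eps^{-1/2}\|g\|_{-5/2}$. Also $\|Kg\|_{2-s}\preceq\|g\|_{-s}$ for $s\in\{1,\frac32\}$, and $\|\nabla Kg\|\preceq\eps^{1-s}\|g\|_{-s}$ for $s\ge1$.
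\item[\rm(e)] Let $z=(t,x)$ and $(\partial_t+A)v=g$ on $[t-1/L,t+1/L]$. Suppose that there $v\preceq1$, $g(y)\preceq\eps^{-1}d(y,z)^{1/2}$, and $\ip g\psi\preceq\rho^{-1}(\rho+d(y,z))^{1/2}$ for $\psi$ at $(y,\rho)$. Let $P$ be the first-order spatial Taylor polynomial of $v$ at $z$. Then $\nabla P\preceq1$ and $v(y)-P(y)\preceq d(y,z)^{3/2}$.
\item[\rm(f)] There is a numerical constant $C_0$ with the following property. Let $g,U_1,U_2,U_3$ be supported in a bounded time interval $J$. Suppose that $|g|_r/M+\sum_jM^{j-1}|U_j|_r\le L^{-C_0}$ for some $M>0$. Then $\eta=\mathcal K_r(g+\sum_jU_j\eta^j)$ has a solution which vanishes before $J$ and satisfies $\tn\eta\preceq|g|_r$ and $\eta\preceq r^{-1}|g|_re_1$.
\end{enumerate}
\end{lemma}

A \emph{window} is an interval $I=[t_0,t_0+T]$ with $T\le L$. For the scheme, $t_0$ is a grid time. Given a window, we multiply $Z_i$ and $b_i$ by $\one_I$ and define, with Wick powers,
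\[
V_i=-3\,\one_I\wick{Z_i^2},\qquad N_i=-\one_I\wick{Z_i^3},\qquad Y_i=K_iN_i,\qquad\Theta_i=K_iV_i,\qquad\widehat\Theta=K\D V .
\]
The differences of the singular products, recentred at $z$, are
\[
\Pi^1_z=\D(VY-bZ)-Y_1(z)\D V,\quad\Pi^2_z=\D(V\Theta-b)-\Theta_1(z)\D V,\quad\Pi^3_z=\D(ZY)-Y_1(z)\D Z .
\]

\begin{proposition}\label{prop:stoch}
For each window, the following bounds hold w.o.p., simultaneously for all test functions $\psi$ at $(z,\rho)$, all cells $B$ in the window, and all functions $v$:
\begin{gather}
\|Z_i\|_{-1/2}+\|V_i\|_{-1}+\|N_i\|_{-3/2}+\|Y_i\|_{1/2}+\|\Theta_i\|_1\preceq1,\label{s1}\\
\|\D Z\|_{-5/2}\preceq\eps^2,\qquad\|\D V\|_{-5/2}\preceq\eps^{3/2},\qquad\|\D N\|_{-5/2}\preceq\eps,\label{s2}\\
\|\D Y\|\preceq\eps^{1/2},\qquad\|\widehat\Theta\|\preceq\eps,\qquad\|\nabla\widehat\Theta\|\preceq1,\label{s3}\\
\ip{V_i(Y_i-Y_i(z))-b_iZ_i}\psi\preceq\rho^{-1/2},\label{s4}\\
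\rho\,|\ip{\Pi^1_z}\psi|+\rho^{1/2}|\ip{\Pi^2_z}\psi|+\rho^{1/2}|\ip{\Pi^3_z}\psi|\preceq\eps^{1/2},\label{s5}\\
\eps^{-5}\int_B|R(V_1v)-vRV_1|\preceq\eps^{3/2}\|v\|_{1/2}.\label{s6}
\end{gather}
\end{proposition}

\section{Mesh-independent a priori bounds}
For a continuum model $i$, a \emph{solution with force $k$} is a locally bounded solution $w$ of
\[
(\partial_t+A)w=-(Z_i+w)^3+c_i(Z_i+w)+k .
\]
Forces always satisfy $\|k\|\preceq1$. For the scheme, a solution is $w=X^m-Z^m$, and $k=0$. We speak of \emph{zero data} on a window if $w(t_0)=0$; then $w$ and $k$ are extended by zero to earlier times. Statements that hold w.o.p.\ do so simultaneously for all solutions.

\begin{lemma}\label{lem:crude}
W.o.p., $\|w\|\preceq\eps^{-1/2}$ in each of the following cases:
\begin{enumerate}
\item[\rm(i)] on $[t_0+1/L,t_0+T]$, for solutions of a continuum model on the window;
\item[\rm(ii)] on windows with $t_0\ge C|\log\eps|$, for the scheme with $X^0=Z^0$ or $\|X^0\|\le\eps^{-5}$;
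\item[\rm(iii)] on $[0,T]$, for either kind of model with zero data at time $0$.
\end{enumerate}
In these cases the truncation in \eqref{scheme} is inactive. For $w_\ell$, and for the scheme with the above initial values, $\E\sup_{[t,t+1]}\|w\|^2\le\eps^{-C}$ uniformly in $t$.
\end{lemma}
\pf{Lemma \ref{lem:crude}}
W.o.p., $Z_i\preceq\eps^{-1/2}$ on the window enlarged by a constant, and $\|Z^0\|\preceq\eps^{-1/2}$. Also $c_i\preceq\eps^{-1}$. Let $M=L^C\eps^{-1/2}$ with $C$ large. In a continuum model the drift is at most $-w^3/16$ where $w\ge M$. Comparison with an ordinary differential equation gives $|w|\le M+C(t-t_0)^{-1/2}$, and $|w|\le M$ for zero data.

For the scheme, let $F=\one_{t\ge0}F_{\tau,h}(X)$ and $v=KF$, so that $|v|\le C\eps^{-7/4}$. We have $w-v=E^mw(0)+RF$ and $RF\preceq\eps^{1/4}$. Hence $|w-v|\le2$ if $w(0)=0$ or $t\ge C|\log\eps|$. Where $v\ge M$ we therefore have $(\partial_t+A)v=F\le-\min(\eps^{-7/4},v^3/16)$. Comparison gives $v\le2M$ after a time bounded by a constant, and at all times for zero data. Lower bounds follow in the same way.

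The moment bounds follow from $|w_\ell(t)|\le C(1+\|c_\ell\|^{1/2}+\sup_{[t-1,t]}\|Z_\ell\|)$ and, for the scheme, from $\|w\|\le C\|w(0)\|+C\eps^{-7/4}$. $\square$

On a window write $w=Y_i+\phi$. Then $-(Z_i+w)^3+c_i(Z_i+w)=N_i+f_i(\phi)$, where
\begin{equation}\label{f}
f_i(\phi)=V_iw-b_i(Z_i+w)-3Z_iw^2-w^3=U_0+U_1\phi+U_2\phi^2-\phi^3 .
\end{equation}
Here $U_0=VY-bZ-3ZY^2-Y^3-bY$, $U_1=V-6ZY-3Y^2-b$ and $U_2=-3(Z+Y)$, with the index $i$ omitted. By \eqref{s1}, \eqref{s4} and Lemma \ref{lem:calc}(b),
\begin{equation}\label{U}
\|U_0\|_{-1}+\|U_1\|_{-1}+\|U_2\|_{-1/2}\preceq1 .
\end{equation}
As in \cite{QW}, we introduce a function that is driven by the exact semigroup:
\[
\bar\phi=e^{-(t-t_0)A}w(t_0)+K[\one_I(f_i(\phi)+k)].
\]
For continuum models $\bar\phi=\phi$. For the scheme,
\begin{equation}\label{diff}
\phi-\bar\phi=(E^m-e^{-(t-t_0)A})w(t_0)+R[\one_If_1(\phi)],\qquad t-t_0\in[t_m,t_{m+1}).
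\end{equation}

\begin{proposition}\label{prop:apriori}
Assume that the bounds of Proposition \ref{prop:stoch} hold, and let $w$ be a solution with $\|w\|\preceq\eps^{-1/2}$ on $I$. Then on $[t_0+1/L,t_0+T-1/L]$
\[
\|w\|_{1/2}+\|\phi\|_1+\|\bar\phi\|_1+\|\nabla\bar\phi\|\preceq1,\qquad\|\phi-\bar\phi\|\preceq\eps .
\]
For zero data these bounds hold on $(-\infty,t_0+T-1/L]$.
\end{proposition}
\pf{Proposition \ref{prop:apriori}}
Let $t_0=0$, omit the index $i$, and write $(\partial_t+A)\bar\phi=f(\bar\phi)+\zeta$.

\emph{Step 1: a barrier.} Let $L^{C}\le M\le\eps^{-2/3}$ with $C$ large, and let $J=[s,s+192M^{-2}]$. Suppose that $\|\bar\phi(s)\|\le M$ and $|\zeta|\le M^3/256$ on $J$. We claim that $|\bar\phi|\le2M$ on $J$, and that $|\bar\phi|\le M/2$ at the end of $J$.

Let $\beta(t)$ decrease linearly from $M$ to $M/4$ on $J$, and take a scale $r\asymp L^{-C_1}/M$. Consider
\[
\eta=\mathcal K_r\big[\one_J\big(f(\beta+\eta)+\beta^3\big)\big].
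\]
By \eqref{U} and Lemma \ref{lem:calc}(c), the source $g=\one_J(U_0+U_1\beta+U_2\beta^2)$ satisfies $|g|_r\preceq rM+r^{3/2}M^2$. The quantity in Lemma \ref{lem:calc}(f) is $O(r+r^{3/2}M+r^2M^2)$, with an exponent independent of $C_1$. So for large $C_1$ there is a solution with $\|\eta\|\preceq M^{1/2}$. Hence $r^{-2}\|\eta\|\preceq M^{5/2}$, and $r^{-2}\|\eta\|\le M^3/256$. It follows that
\[
(\partial_t-\Delta)(\beta+\eta)-f(\beta+\eta)=\dot\beta+\beta^3-r^{-2}\eta\ge\tfrac1{256}M^3\ge\zeta .
\]
The comparison principle gives $\bar\phi\le\beta+\eta$. Replacing $\beta$ by $-\beta$ gives the lower bound, and the claim follows.

\emph{Step 2: the supremum norm.} Put $\theta(t)=\min(t,1)$ and $\mathcal M=1+\sup_I\theta^{1/2}\|\phi(t)\|$. The hypothesis on $w$ gives $f(\phi)\preceq\eps^{-1}(1+|\phi|)$. By \eqref{diff} and \eqref{semi}, $\bar\phi\preceq\eps^{-1/2}$ and
\begin{equation}\label{diff2}
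\|\phi(t)-\bar\phi(t)\|\preceq\eps^{3/2}(t+\eps^2)^{-1}+\eps\mathcal M\theta^{-1/2}.
\end{equation}
On the relevant range $f'\preceq\eps^{-1}$. Hence $\zeta\preceq\mathcal M/\theta$, and $|\zeta|\le\Gamma^3\theta^{-3/2}$ with $\Gamma=L^C\mathcal M^{1/3}$.

Fix $t$ and put $M=100\,\Gamma\theta(t)^{-1/2}$. We claim that $\|\bar\phi(t)\|\le2M$. This is clear if $M\ge\|\bar\phi\|$. Otherwise start at time $t-\theta(t)/2$ and apply Step 1 with the levels $2^nM,2^{n-1}M,\dots,2M$, where $2^nM$ is the first such level above $\|\bar\phi\|$. This takes time at most $64M^{-2}\le\theta(t)/2$. Then apply Step 1 repeatedly with the level $M$, up to time $t$. This proves the claim.

Together with \eqref{diff2} we obtain $\mathcal M\preceq\mathcal M^{1/3}+\eps\mathcal M$, so $\mathcal M\preceq1$. Thus $\bar\phi,\zeta\preceq1$ and $\phi-\bar\phi\preceq\eps$ for $t\ge1/(2L)$.

\emph{Step 3: regularity.} Let $\chi(t)$ be a smooth cutoff supported in $[1/(2L),T]$ and equal to one on $[1/L,T-1/L]$. The function $v=\chi\bar\phi$ satisfies
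\[
v=\mathcal K_r\big[\chi U_0+U_1v+U_2\chi\bar\phi^2+\chi(\zeta-\bar\phi^3)+\dot\chi\bar\phi+r^{-2}v\big].
\]
We have $[\chi\bar\phi^2]_1\preceq1+[v]_1$. Lemma \ref{lem:calc}(b), (d) and \eqref{U} therefore give $\tn v\preceq1+r\tn v$, with an exponent independent of $r$. The choice $r\asymp L^{-C}$ yields $\tn v\preceq1$, and the assertions follow.

For zero data the equation also holds at negative times, with vanishing coefficients and $\phi=0$. The same argument applies with $\theta\equiv1$ and without the lower cutoff. $\square$

\section{Uniform-in-time strong convergence}
\subsection{Shadowing by a solution with a small force}
\begin{proposition}\label{prop:shadow}
Let $1\le T\le L-1$. Put $J=[t_0+5/L,t_0+T]$, or $J=[t_0,t_0+T]$ in the case of zero data. W.o.p.\ the following holds for every solution $w_1$ of model 1, with force $k$, such that $\|w_1\|\preceq\eps^{-1/2}$ on $[t_0,t_0+T+1]$. There is a solution $w_2$ of model 2 on $J$, with force $k+\tilde k$, such that
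\[
\tilde k\preceq\eps^{1/2}e_1,\qquad\|w_2-w_1\|\preceq\eps^{1/2}\quad\text{on }J,
\]
and $w_2(t_0)=0$ for zero data. If model 1 is a continuum model, then
\begin{equation}\label{form}
w_2=\D Y+(1+\widehat\Theta)w_1+O(\eps^{1/2}e_1),
\end{equation}
where $\D Y$ and $\widehat\Theta\preceq\eps$ do not depend on $w_1$.
\end{proposition}
\pf{Proposition \ref{prop:shadow}}
By Proposition \ref{prop:apriori}, $\|w_1\|_{1/2}\preceq1$ on a window $I=[s,t_0+T+\frac12]$ with $s\le t_0+2/L$. For zero data take $s=t_0$. From now on all objects refer to $I$, and we apply Proposition \ref{prop:apriori} once more on this window. All points below lie within time $1/L$ of $J$.

\emph{Step 1: expansion of $w_1$.} Fix $z$ and put $a=w_1(z)$. By \eqref{f},
\[
f_1(\phi_1)-aV_1=\big[V_1(Y_1-Y_1(z))-b_1Z_1\big]+V_1(\phi_1-\phi_1(z))-3Z_1w_1^2-w_1^3-b_1w_1 .
\]
By \eqref{s4} and Lemma \ref{lem:calc}(b), this is $O(\rho^{-1/2})$ when tested at $(z,\rho)$. Moving the base point to $y$ adds $(w_1(y)-a)V_1$. So Lemma \ref{lem:calc}(e) applies to $\bar\phi-aKV_1$. It yields an affine function $P_z$ of the space variable with $\nabla P_z\preceq1$ and
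\begin{equation}\label{exp}
\bar\phi(y)=P_z(y)+aKV_1(y)+O(d(y,z)^{3/2}).
\end{equation}
Next, $f_1(\phi_1)=V_1w_1+O(\eps^{-1/2})$ on $I$. Hence \eqref{diff}, \eqref{semi} and \eqref{s6} give
\begin{equation}\label{exp2}
\phi_1=\bar\phi+w_1RV_1+\mathcal E,\qquad\eps^{-5}\int_B|\mathcal E|\preceq\eps^{3/2}\quad\text{for every cell }B .
\end{equation}
Note that $RV_1\preceq\eps$ and $RN_1\preceq\eps^{1/2}$.

\emph{Step 2: the corrector.} Put
\[
\bar w=\bar\phi+KN_1,\qquad\tilde\phi=\bar\phi+\widehat\Theta\bar w,\qquad G=f_2(\tilde\phi)-f_1(\phi_1).
\]
Then $\bar w-w_1\preceq\eps^{1/2}$, $\tilde\phi-\phi_1\preceq\eps$ and $\|\tilde\phi\|_1\preceq1$. The residual of $\tilde\phi$ in model 2 is
\[
\mathrm{res}=f_2(\tilde\phi)+k-(\partial_t+A)\tilde\phi=G-(\partial_t+A)(\widehat\Theta\bar w).
\]
Our goal is to show that
\begin{equation}\label{res}
\|\one_J\,\mathrm{res}\|_{-1}\preceq\eps^{1/2}.
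\end{equation}
Within distance $C\eps$ of $z$, \eqref{exp} and \eqref{exp2} give
\[
\phi_1=P_z+a\Theta_1+\mathcal E+O(\eps^{3/2}),\qquad\tilde\phi=P_z+a\Theta_2+O(\eps^{3/2}).
\]
There $w_1$ and $Y_2+\tilde\phi$ both equal $a+O(\eps^{1/2})$, and their squares equal $2a(Y_i+\phi_1(z))-a^2+O(\eps)$. Inserting this in \eqref{f}, we find $G+V_1\mathcal E=G_z+O(\eps^{1/2})$, where
\begin{align*}
G_z&=\D\big[V(Y+P_z+a\Theta)-b(Z+a)-3Z\big(2aY+2a\phi_1(z)-a^2\big)\big]\\
&=\Pi^1_z+a\Pi^2_z-6a\Pi^3_z+\big(P_z+Y_1(z)+a\Theta_1(z)\big)\D V-3a^2\D Z .
\end{align*}
Let $d(z,z')\le C\rho$ and $a'=w_1(z')$. A direct computation gives
\[
G_z-G_{z'}=(a-a')(\Pi^2_z-6\Pi^3_z)+q\,\D V-3\big[(a-a')^2+2a'(\phi_1(z)-\phi_1(z'))\big]\D Z,
\]
with $q=P_z-P_{z'}+(a-a')\Theta_1(z)$. Here $a-a'\preceq\rho^{1/2}$, and the square bracket is $O(\rho)$. Subtracting the expansions \eqref{exp} at $z$ and $z'$ shows that $q\preceq\rho^{3/2}$ within distance $C\rho$ of $z$. Since $q$ is affine, $q\psi$ is $O(\rho^{3/2})$ times a test function. Thus \eqref{s2} and \eqref{s5} give $\ip{G_z-G_{z'}}\psi\preceq\eps^{1/2}$.

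By Lemma \ref{lem:calc}(a) and the bound for $\mathcal E$, we conclude that $\ip{G-G_z}\psi\preceq\eps^{1/2}$. The coefficient of $\D V$ in $G_z$ is $a+O(\rho)$ on the support of $\psi$. Using \eqref{s2} and \eqref{s5} again,
\begin{equation}\label{G}
\ip{G-a\D V}\psi\preceq\eps^{1/2}\rho^{-1}.
\end{equation}

Let $\bar a=\bar w(z)$ if the support of $\psi$ does not meet $\partial D$, and $\bar a=0$ otherwise. In both cases $\bar a-a$ and $\bar w-\bar a$ are $O(\rho^{1/2})$ on the support. In the second case $\widehat\Theta\bar w$ vanishes on $\partial D$ together with its gradient. We may therefore integrate by parts without boundary terms:
\[
\ip{(\partial_t+A)(\widehat\Theta\bar w)-\bar a\D V}\psi=\ip{\widehat\Theta(\bar w-\bar a)}{(-\partial_t-\Delta)\psi}\preceq\eps\rho^{-3/2}.
\]
Also $(\bar a-a)\ip{\D V}\psi\preceq\eps^{3/2}\rho^{-2}$. With \eqref{G} this gives $\ip{\mathrm{res}}\psi\preceq\eps^{1/2}\rho^{-1}$. Pointwise,
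\[
\mathrm{res}=(G-\bar w\D V)-\widehat\Theta\,(N_1+f_1(\phi_1)+k)+2\nabla\widehat\Theta\cdot\nabla\bar w\preceq\eps^{-1/2},
\]
by \eqref{s3} and $\nabla\bar w\preceq\eps^{-1/2}$. Lemma \ref{lem:calc}(c) now proves \eqref{res}.

\emph{Step 3: removing the residual.} We have $f_2(\tilde\phi+\eta)-f_2(\tilde\phi)=\Xi_1\eta+\Xi_2\eta^2-\eta^3$, where $\|\one_J\Xi_j\|_{-1}\preceq1$ by \eqref{U}. Lemma \ref{lem:calc}(f), with $M=1$ and $r\asymp L^{-C}$, gives a solution of
\[
\eta=\mathcal K_r\big[\one_J\big(\mathrm{res}+f_2(\tilde\phi+\eta)-f_2(\tilde\phi)\big)\big]
\]
with $\eta\preceq\eps^{1/2}e_1$. Then $w_2=Y_2+\tilde\phi+\eta$ solves model 2 on $J$ with force $k-r^{-2}\eta$. The remaining assertions follow from \eqref{s3}, because $\bar\phi=\phi_1$ and $\bar w=w_1$ for a continuum model. $\square$

\subsection{Swapping the order of two solutions}
\begin{proposition}\label{prop:swap}
There is a bounded deterministic function $k_*$ on $[0,1]$ with the following property. For every small dyadic $\ell$, with probability at least $1/2$, every solution of model $\ell$ on $[0,1]$ with force $k_*(t)e_1$ lies, at time $1$, above every solution with force $0$.
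\end{proposition}
\pf{Proposition \ref{prop:swap}}
We fix one admissible value of $\kappa$.

\emph{Step 1: lifting.} In the model $\ell=\eps$, let $w,w'$ be solutions with forces $k,k'$. Assume that $w$ satisfies the conclusion of Proposition \ref{prop:apriori} on $J=[s,s+1/L]$, and let $0<\alpha\preceq1$. We claim that for a suitable $C$
\begin{equation}\label{lift}
w'(s)\ge w(s)-\alpha e_1,\quad k'-k\ge L^C\alpha e_1\text{ on }J\qquad\Longrightarrow\qquad w'(s+1/L)\ge w(s+1/L).
\end{equation}
Write $f(\phi+v)-f(\phi)=\Xi_1v+\Xi_2v^2-v^3$, and let $\beta$ decrease linearly from $1$ to $0$ on $J$. By Lemma \ref{lem:calc}(f), with $M=\alpha$ and $r\asymp L^{-C}$, the equation
\[
\eta=\mathcal K_r\big[\one_J(\Xi_1v+\beta\Xi_2v^2-\beta^2v^3)\big],\qquad v=\eta-\alpha e_1,
\]
has a solution $\eta\preceq\alpha e_1$. The function $w+\beta v$ is a solution with force
\[
k+\dot\beta v-\beta(r^{-2}\eta+\lambda_1\alpha e_1)\le k+L^C\alpha e_1 .
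\]
It starts at $w(s)-\alpha e_1$ and ends at $w(s+1/L)$. The comparison principle gives \eqref{lift}.

\emph{Step 2: induction over scales.} Put $\ell_j=2^{-j}$ and $L_j=\ell_j^{-\kappa}$. For a large $j_0$ define
\[
s_j^-=\sum_{i>j}6/L_i,\qquad s_j=\tfrac12+\sum_{j_0\le i\le j}1/L_i,\qquad\theta_j=\sum_{i>j}\ell_i^{1/3},
\]
so that $s_j^-\le1/4$ and $s_j\le1$ for $j\ge j_0$. Let $k_*=L_{j_0}^{C_*}$ on $(\frac12,s_{j_0}]$, let $k_*=\ell_j^{1/4}$ on $(s_{j-1},s_j]$ for $j>j_0$, and let $k_*=0$ elsewhere. At level $j$ we use Lemma \ref{lem:crude} and Propositions \ref{prop:apriori} and \ref{prop:shadow} with $\eps=\ell_j$, on a bounded number of deterministic windows. For large $j_0$, the corresponding events hold for all $j\ge j_0$ with probability at least $1/2$. On their intersection we prove:

\smallskip
$(S_j)$ \emph{If $w,w'$ solve model $\ell_j$ on $[s_j^-,\infty)$ with $|k|\le\theta_je_1$ and $|k'-k_*e_1|\le\theta_je_1$, then $w'(s_j)\ge w(s_j)$.}
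\smallskip

Let $j=j_0$. The value $w'(\frac12)$ does not depend on the force after time $\frac12$. So the gradient bound of Proposition \ref{prop:apriori} gives $w'(\frac12)-w(\frac12)\preceq e_1$, with an exponent independent of $C_*$. Choosing $C_*$ large, \eqref{lift} gives $(S_{j_0})$.

Let $j>j_0$. Proposition \ref{prop:shadow} shadows $w,w'$ by solutions $w_2,w_2'$ of model $\ell_{j-1}$ on $[s_{j-1}^-,2]$. We continue these with the original forces. The forces change by at most $\ell_j^{1/3}e_1$, so $(S_{j-1})$ gives $w_2'\ge w_2$ at time $s_{j-1}$. In the difference of the two formulas \eqref{form}, the term $\D Y$ cancels. Hence $w'\ge w-L_j^C\ell_j^{1/2}e_1$ at time $s_{j-1}$. On $(s_{j-1},s_j]$ we have $k'-k\ge(\ell_j^{1/4}-2\theta_j)e_1$, and \eqref{lift} gives $(S_j)$.

For $\ell=\ell_j$, the order at time $s_j$ persists up to time $1$ because $k_*\ge0$. $\square$

For $u=Z_\ell+w$, a force $k(t)e_1$ is the same as a shift of $\xi$ by $\sigma^{-1}e^{\ell^2\lambda_1}k(t)e_1$. In this variable, the event in Proposition \ref{prop:swap} depends only on the noise on $[0,1]$. Let $\mathbb P$ and $\mathbb P'$ be the laws of this noise and of its shift by $k_*$. We couple two white noises $\xi,\xi'$ as follows. With conditional probability $\min(1,\mathrm d\mathbb P/\mathrm d\mathbb P')$, evaluated at the shifted noise, let $\xi'$ be the shift of $\xi$. Complete the coupling so that $\xi'$ has law $\mathbb P$. By the Cameron--Martin formula, the shift occurs together with the event of Proposition \ref{prop:swap} with probability at least $p_0>0$, where $p_0$ is independent of $\ell$.

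We repeat this on successive unit intervals until the first success, and use equal noises afterwards. Thus any two unforced solutions can be coupled so that
\begin{equation}\label{couple}
\text{a prescribed one is above the other from time $n$ on, with probability at least }1-(1-p_0)^n .
\end{equation}

\subsection{The uniform-in-time error bound}
\begin{proposition}\label{prop:key}
Let $\ell\in[\eps,2\eps]$ be dyadic, and let $w_1$ be an unforced solution of model 1. Then
\[
\E\sup_{t-1\le s\le t}\|w_1(s)-w_\ell(s)\|\preceq\eps^{1/2}
\]
for all $t\ge1$ if $w_1(0)=0$. The bound holds for $t\ge C|\log\eps|$ if $w_1$ is the scheme with $\|X^0\|\le\eps^{-5}$, or a continuum solution started from zero at a negative time.
\end{proposition}
\pf{Proposition \ref{prop:key}}
Choose $T=C|\log\eps|$ so that $(1-p_0)^{T-4}\le\eps$.

\emph{Step 1: trapping.} If $t\ge C'|\log\eps|$ with $C'$ large, choose $t_0$ with $t-t_0\in[T,T+1]$. Otherwise we have zero data and take $t_0=0$. Lemma \ref{lem:crude} and Proposition \ref{prop:shadow} give, w.o.p., a shadow $w_2$ of $w_1$ on an interval $J$ ending at $t+2$. Its force is bounded by $\vartheta e_1$, where $\vartheta=L^C\eps^{1/2}$.

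Let $u^\pm=Z_\ell+w^\pm$ solve model 2 with the forces $\pm\vartheta e_1$. At the beginning of $J$ they start from the constants $\pm\eps^{-1}$ in the first case, and both from $Z_\ell(0)$ in the second. Always $v:=u^+-u^-\ge0$. On an event $\Omega_0$ of overwhelming probability, the comparison principle places $w_2$ and $w_\ell$ between $w^-$ and $w^+$. There,
\begin{equation}\label{trap}
|w_1-w_\ell|\le v+O(\eps^{1/2})\quad\text{on }J .
\end{equation}
We include in $\Omega_0$ the conclusion of Proposition \ref{prop:apriori} for $w^\pm$ on $J'=[t-2,t+1]\cap J$.

\emph{Step 2: comparison in law.} Let $\Phi(u)$ be $\int_{J'}\int_Du\,e_1$, truncated at $\pm L^C$. This functional is monotone. For large $C$ the truncation is inactive at $u^\pm$ w.o.p., and we include this in $\Omega_0$. Removing the forces changes the laws of $u^\pm$ by at most $C\vartheta|J|^{1/2}$ in total variation, by the Cameron--Martin theorem. Without forces the two laws coincide in the second case. In the first case \eqref{couple} applies, with the solution from $-\eps^{-1}$ as the upper one. Hence $\E[\Phi(u^+)-\Phi(u^-)]\preceq\eps^{1/2}$. Since $\Phi(u^+)\ge\Phi(u^-)$,
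\begin{equation}\label{I}
\E[\one_{\Omega_0}\mathcal I]\preceq\eps^{1/2},\qquad\mathcal I=\int_{J'}\int_Dv\,e_1 .
\end{equation}

\emph{Step 3: the supremum norm.} On $\Omega_0$ we have $(\partial_t+A)v=Uv+2\vartheta e_1$ with $\|\one_{J'}U\|_{-1}\preceq1$, by \eqref{U}. Let $J_n=[t-1-n/L,t+n/L]$ and $\mathcal M_n=\sup_{J_n}\|v\|$. Let $\chi$ be a cutoff equal to one on $J_n$ and supported in $J_{n+1}$. As in Step 3 of the proof of Proposition \ref{prop:apriori}, $[\chi v]_1\preceq\mathcal M_{n+1}+\vartheta$.

Within distance $C\rho$ of any point there is a ball of radius $c\rho$ on which $e_1\ge c\rho$. Since $v\ge0$, the choice $\rho\asymp L^{-C}$ gives
\[
\mathcal M_n\le C\rho[\chi v]_1+C\rho^{-6}\mathcal I\le\tfrac12(\mathcal M_{n+1}+\vartheta)+L^C\mathcal I .
\]
After $\lceil\log_2(1/\eps)\rceil$ iterations we obtain $\mathcal M_0\preceq\mathcal I+\eps^{1/2}$. With \eqref{trap} and \eqref{I}, this bounds the contribution of $\Omega_0$. That of its complement is negligible by the moment bounds of Lemma \ref{lem:crude}. $\square$

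\pf{Theorem \ref{th:strong}}
Choose $\kappa$ so that $L^C\le\eps^{-\delta}$. Proposition \ref{prop:key} for two continuum models shows that $w_{2^{-j}}$ is a Cauchy sequence for the norm $\sup_t\E\|\cdot\|$. It also gives the rate in (i), for all small $\ell$. In particular $\sup_t\E\|w(t)\|<\infty$.

Let $w^{(s)}$ be the corresponding limit started from zero at time $-s<0$. The same proposition gives $\E\|w^{(s)}(t)-w(t)\|\le C\ell^{1/4}$ whenever $t\ge C|\log\ell|$. Hence this quantity is at most $Ce^{-ct}$. Since $Z(t)+w^{(s)}(t)$ has the law of $u(t+s)$, the laws of $u(t)$ converge exponentially fast in $\mathcal W_1$. This proves (i).

Proposition \ref{prop:key} for the scheme, together with (i), gives \eqref{main1} in the cases (ii) and (iii). The Green function of $A$ is at most $C/|x-x'|$, so \eqref{cov} gives $\E\|Z^m-Z_\ell(t_m)\|_{H^{-1}}^2\preceq\eps$. By Weyl's law, $\E\|Z_\ell-Z\|_{H^{-1}}^2\le C\ell$. The upper bound in \eqref{main2} follows.

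For the lower bound, let $\mathsf P$ be the spectral projection of $A$ onto the eigenvalues above $\Lambda\eps^{-2}$. Weyl's law and the equivalence of Gaussian moments give $\E\|\mathsf PZ\|_{H^{-1}}\ge c\eps^{1/2}\Lambda^{-1/4}$. The eigenvalues of $A_h$ dominate those of $A$, and there are at most $Ch^{-3}$ of them. Hence $\E\|Z^m\|_{L^2}^2=\operatorname{Tr}Q\le C/\eps$. Since $\|\mathsf Pv\|_{H^{-1}}\le\eps\Lambda^{-1/2}\|v\|_{L^2}$, the bound \eqref{main1} yields
\[
\E\|\mathsf Pu(t_m)\|_{H^{-1}}-\E\|\mathsf PX^m\|_{H^{-1}}\ge\eps^{1/2}\big(c\Lambda^{-1/4}-C\Lambda^{-1/2}\big)-C\eps .
\]
The functional $\|\mathsf P\cdot\|_{H^{-1}}$ is 1-Lipschitz, and a large fixed $\Lambda$ completes the proof. $\square$

\section{Mixing and invariant measures}
The strong order exceeds $1/4$. This allows us to couple two numerical solutions exactly, without a further stability estimate.

\pf{Theorem \ref{th:mix}}
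Let $t_n\asymp C|\log\eps|$ with $C$ large. Let $X,X'$ solve \eqref{scheme} with the same noise, from initial values $x,x'$ of norm at most $\eps^{-5}$. Put $v=X'-X$, and choose $n_0$ with $t_n-t_{n_0}\in[\frac12,1]$. By Proposition \ref{prop:key} and Lemma \ref{lem:crude}, outside an event of probability $O(\eps^{1/6})$,
\begin{equation}\label{close}
\|v^m\|\le\eps^{1/3},\qquad\|X^m\|\preceq\eps^{-1/2}\qquad(n_0\le m\le n).
\end{equation}
Let $\beta_m=(n-m)/(n-n_0)$ and $\widehat X^m=X^m+\beta_mv^m$. Then $\widehat X^{n_0}=X'^{\,n_0}$ and $\widehat X^n=X^n$. Write $F=F_{\tau,h}$ and $g^m=F(X'^{\,m})-F(X^m)$. The sequence $\widehat X$ solves \eqref{scheme} with the additional term $\tau P_hk^{m-1}$, where
\[
k^m=\frac{\beta_{m+1}-\beta_m}\tau\,(v^m+\tau g^m)+\Big[\beta_mg^m-F(X^m+\beta_mv^m)+F(X^m)\Big].
\]
Under \eqref{close} the truncation is inactive, and the terms linear in $v^m$ cancel in the square bracket. Hence $k^m\preceq|v^m|+\eps^{-1/2}|v^m|^2\preceq\eps^{1/6}$.

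Replace $k^m$ by zero whenever $\|k^m\|>\eps^{1/10}$. The resulting shift of the noise is adapted. By Girsanov's theorem and Pinsker's inequality, it changes the law of the noise by at most $C\eps^{1/10}$ in total variation. Under \eqref{close}, the solution from $x'$ driven by the shifted noise ends at $X^n$. So the $n$-step transition kernel $\mathcal P$ satisfies
\begin{equation}\label{tv}
\|\mathcal P(x,\cdot)-\mathcal P(x',\cdot)\|_{TV}\le\eps^{1/20}\qquad(\|x\|,\|x'\|\le\eps^{-5}).
\end{equation}

We conclude by Harris' argument in the form of \cite{HM}. Let $\mathcal V(x)=\eps^3\|x\|$. By \eqref{semi} and the boundedness of $F$, $\mathcal{PV}\le\eps\mathcal V+\eps$. Consider the distance $\one_{x\ne x'}(1+\mathcal V(x)+\mathcal V(x'))$. If $\mathcal V(x)+\mathcal V(x')\le\eps^{-2}$, the coupling from \eqref{tv} contracts its expectation by the factor $\eps^{1/30}$. Otherwise every coupling does. Thus $\mathcal P$ is a contraction in the weighted total variation norm. Its fixed point $\nu_{\tau,h}$ is the unique invariant measure of the scheme, and
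\[
\|\Law(X^m)-\nu_{\tau,h}\|_{TV}\le C\eps^{\lfloor m/n\rfloor/30}(1+\|X^0\|).
\]
Since $t_n\le C|\log\eps|$, this is the claimed bound. The Wasserstein bounds follow by letting $m\to\infty$ in \eqref{main2}. $\square$

\pf{Corollary \ref{cor:gibbs}}
Fix $h$ and let $\tau\to0$. On bounded time intervals the scheme converges to a gradient diffusion on $V_h$ with Lipschitz drift. Its reversible measure $\tilde\nu_h$ is defined like $\nu_h$, with the potential replaced by the primitive of the truncated nonlinearity. The bounds of Theorems \ref{th:strong}(iii) and \ref{th:mix} and of Lemma \ref{lem:crude} are uniform in $\tau$, and they pass to the limit.

In particular the semigroup converges to equilibrium in $L^2(\tilde\nu_h)$ at rate $c$ on bounded functions. By the spectral theorem, the spectral gap is at least $c$. Letting $t\to\infty$, we also obtain
\[
\mathcal W_1(\tilde\nu_h,\nu)\le Ch^{1/2-\delta},\qquad\tilde\nu_h(\|v\|>h^{-0.55})\le h^{10},\qquad\int\|v\|^2\dd\tilde\nu_h\le Ch^{-4}.
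\]
The two potentials agree for $|v|\le h^{-0.55}$, and elsewhere the quartic one is at least as large. Hence $\nu_h=g\tilde\nu_h$ with $0\le g\le1+2h^{10}$, and $|g-1|\le2h^{10}$ on $\{\|v\|\le h^{-0.55}\}$. Therefore $\mathcal W_1(\nu_h,\tilde\nu_h)\le C\int\|v\|\,|g-1|\dd\tilde\nu_h\le Ch$. $\square$

\section{Conclusion}
A linearly implicit finite element scheme with the counterterm \eqref{dcounter} approximates the dynamical $\Phi^4_3$ model uniformly in time, with optimal order up to an arbitrarily small loss. It reaches equilibrium in a time of order $|\log\eps|$, for every $\mu$ and $\sigma$. The error bounds concern first moments, and their constants depend on $D$, $\mu$ and $\sigma$. We have not shown that smooth observables converge with twice the strong order, as they do in the setting of \cite{QW}. That question, and bounds independent of the size of $D$, are not settled here.

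\section*{Appendix}
A smooth dyadic partition in the distance between $z$ and $y$ gives $K=K_0+\sum_\rho K_\rho+K_\infty$, where the sum is over the scales. By \eqref{heat}, $K_\rho(z,\cdot)$ is $C\rho^2$ times a test function at $(z,\rho)$. Each derivative in $x$ costs a factor $\rho^{-1}$, and each derivative in $t$ a factor $\rho^{-2}$. The piece $K_0$ is supported within distance $C\eps$, with $\int|K_0|\le C\eps^2$ and $\int|\nabla K_0|\le C\eps$. The tail $K_\infty$ and its derivatives are sums of test functions at the largest scale, with total weight $O(1)$.

\medskip
\pf{Lemma \ref{lem:calc}}
(a) Let $(\chi_{n,y})_y$ be a smooth partition of unity at scale $2^{-n}\rho$ with centres $y\in\R\times\bar D$, and put $G^n=\sum_y\chi_{n,y}G_y$. Then
\[
\ip{G^{n+1}-G^n}\psi=\sum_{y,y'}\ip{G_{y'}-G_y}{\chi_{n,y}\chi_{n+1,y'}\psi}.
\]
There are at most $C2^{5n}$ nonzero terms, and each product is $C2^{-5n}$ times a test function. So the sum is at most $C\lambda$. The same bound holds for $G^0-G_z$, and for $G-G^n$ when $2^{-n}\rho=\eps$. The number of levels is at most $C|\log\eps|$.

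(b) Apply (a) with $G=gv$ and $G_z=gv(z)$.

(c) Use a Whitney partition of $J\times D$ towards the ends of $J$. It splits $\one_J\psi$ into test functions supported in $J$, with total weight $C(\rho'/\rho)^2$ at each scale $\rho'\le\rho$. What remains is a layer of duration $C\eps^2$, where the supremum bound is used. Sum over $\rho'$.

(d) If $\|g\|_{-s}\le1$, then $|K_\rho g|\le C\rho^{2-s}$ and $|\nabla K_\rho g|\le C\rho^{1-s}$. Increments of $K_\rho g$ over a distance $d$ are at most $C\rho^{2-s}\min(1,d/\rho)$. Sum over the pieces. For $\mathcal K_r$, the part at distances beyond $r$ is a sum of test functions at scale $r$ with total weight $Cr^2$.

(e) After a cutoff in time we may assume that $v=Kg$, with the same hypotheses on $g$. Let $d=d(y,z)\le1/L$; the other case is trivial. A piece with $\rho\le d$ is $O(\rho d^{1/2})$ at $y$ and at $z$, and its gradient at $z$ is $O(\rho^{1/2})$. For a piece with $\rho>d$, the Taylor remainder is $O(d^2\rho^{-1/2})$. The sum is $O(d^{3/2})$.

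(f) The norm $\tn\cdot$ is submultiplicative. By (b) and (d), the right-hand side is a contraction of the ball of radius $M$, with constant $1/2$. The last bound follows from the gradient bound and $\eta|_{\partial D}=0$. $\square$

\medskip
\pf{Proposition \ref{prop:stoch}}
\emph{Step 1: reduction to second moments.} All random variables below lie in a sum of Wiener chaoses of order at most five. By hypercontractivity, such a variable is w.o.p.\ at most $L$ times its $L^2(\Omega)$-norm. This holds simultaneously for polynomially many variables.

A test function extends across $\partial D$ with comparable bounds. Its Fourier coefficients on a surrounding box decay like $|n|^{-5}$, $n\in\mathbb Z^4$, and are summable. It therefore suffices to bound second moments for deterministic $\psi$ with $|\psi|\le\rho^{-5}$, supported in a ball of radius $C\rho$.

\emph{Step 2: Wick powers.} By \eqref{cov}, $Z_i$ has variance $O(\eps^{-1})$. For the scheme, $Q\le C\eps^{-2}A_h^{-2}$ and $I-E^n\le C\eps^{-2}t_n$ on $V_h$. With \eqref{sob} this gives
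\[
\E|Z^m(x)-Z^n(x')|^2\le C\eps^{-4}(|t_m-t_n|+|x-x'|).
\]
The same bound holds for $Z_\ell$. Gaussian chaining gives $\|Z_i\|\preceq\eps^{-1/2}$ w.o.p. For $n=1,2,3$, Wick's formula and \eqref{cov} yield
\[
\E\ip{\wick{Z_i^n}}\psi^2\preceq\rho^{-n},\qquad\E\ip{\D\wick{Z^n}}\psi^2\preceq\eps^{5-n}\rho^{-5}.
\]
In the second bound one factor is $\D Z$, and the other covariances are bounded by $O(\eps^{-1})$. Together with Lemma \ref{lem:calc}(d) and $\|Rg\|\preceq\eps^2\|g\|$, this proves \eqref{s1}--\eqref{s3}.

\emph{Step 3: products.} Let $(n,n')\in\{(2,3),(2,2),(1,3)\}$ and $\gamma=2-(n+n')/2$. Let $K_{>\rho}$ be the sum of the pieces of $K$ above scale $\rho$, and put $H_i=K_i-K_{>\rho}$. Then $H_i\lhd\rho^sd^{-3-s}$ for $0\le s\le2$, and $\D H\lhd\eps^2d^{-5}$. Let $\mathcal T_i$ be $V_iH_iN_i-b_iZ_i$, $V_iH_iV_i-b_i$ or $Z_iH_iN_i$, respectively. We claim that
\begin{equation}\label{T}
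\E\ip{\mathcal T_i}\psi^2\preceq\rho^{2\gamma},\qquad\E\ip{\D\mathcal T}\psi^2\preceq\eps\rho^{2\gamma-1}.
\end{equation}
In the Wick expansion, the term with $j$ contractions is a multiple of
\[
\iint\psi(y)\Gamma(y,y')\wick{Z_i(y)^pZ_i(y')^q}\dd y\dd y',\qquad\Gamma=\one_I(y)\one_I(y')H_iC_i^j,
\]
with $p=n-j$ and $q=n'-j$. For any kernel $\Gamma$, the second moment of such an integral is at most
\[
L^C\int|\psi(y_1)\psi(y_2)|\,|\Gamma(y_1,y_1')\Gamma(y_2,y_2')|\,d(y_1,y_2)^{-p}d(y_1',y_2')^{-q}.
\]
By \eqref{conv}, this is $O(\lambda^2\rho^{-p-q})$ if $\Gamma\lhd\lambda d^{-5}$ and $p+q\le5$. It is $O(\lambda^2\rho^{1-p-q})$ if $\Gamma\lhd\lambda d^{-9/2}$, $q\ge2$ and $p+q\le6$. The covariance of $\D Z$ is $O(\eps d^{-2})$. So replacing one factor $Z_i$ by $\D Z$ multiplies the bound by $\eps$ and raises $p$ or $q$ by one.

For $j=0$ we use $\Gamma\lhd\rho^{3/2}d^{-9/2}$, and for $j=1$ we use $\Gamma\lhd\rho d^{-5}$. In both cases $\D\Gamma\lhd\eps^{2-j}d^{-5}$. These bounds give \eqref{T} for all terms with $j\le1$.

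For $j=2$ the combinatorial factor is $18$ in both cases with $n=2$. Put $\Gamma_i=18\,\one_I(y')H_iC_i^2$, so that $\Gamma_i\lhd d^{-5}$ and $\D\Gamma\lhd\eps^2d^{-7}$. For $y$ in the window let $\beta_i(y)=\int\Gamma_i(y,y')\dd y'-b_i(y)$. By \eqref{counter}, $\beta_i-\mu$ involves only $K_{>\rho}$ and points $y'$ before $t_0$. Hence $\beta_i\preceq1$, and at time $t$
\[
\D\beta\preceq\eps^2\rho^{-2}+\eps^2(t-t_0+\eps^2)^{-1},\qquad\text{so that}\qquad\int_{I\times D}|\psi\,\D\beta|\preceq\eps^2\rho^{-2}.
\]
This settles $(n,n')=(2,2)$. For $(2,3)$ the remaining term is
\[
\beta_i(y)Z_i(y)+\int\Gamma_i(y,y')\big(Z_i(y')-Z_i(y)\big)\dd y' .
\]
The bounds above cover this expression and all parts of its difference, except for the integral of $\D\Gamma$ against $Z_2(y')-Z_2(y)$. By \eqref{heat},
\[
|\widetilde K_2(y',\bar y)-\widetilde K_2(y,\bar y)|\le Cd(y,y')^{1/2}\big(d(y,\bar y)^{-7/2}+d(y',\bar y)^{-7/2}\big).
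\]
Moreover $d^{1/2}\D\Gamma\lhd\eps^{1/2}d^{-5}$. So this part, tested with $\psi$, is the Wiener integral of a function bounded by $L^C\eps^{1/2}\int|\psi(y)|d(y,\bar y)^{-7/2}\dd y$. By \eqref{conv} its variance is $O(\eps\rho^{-2})$. This proves \eqref{T}.

It remains to recentre. Let $\mathsf A_i$ and $\mathsf B_i$ be the two Wick powers, of degrees $n$ and $n'$. Then
\[
\mathsf A_i\big(K_i\mathsf B_i-K_1\mathsf B_1(z)\big)=\mathsf A_iH_i\mathsf B_i+\mathsf A_ig_i,\qquad g_i=K_{>\rho}\mathsf B_i-K_1\mathsf B_1(z).
\]
By Step 2, $g_i\psi$ is $O(\rho^{2-n'/2})$ times a test function, and $\psi\,\D g$ is $O(\eps^{1/2}\rho^{(3-n')/2})$ times a test function. Also $\ip{\D\mathsf A}\psi\preceq\eps^{1/2}\rho^{-(n+1)/2}$. Thus $\ip{\mathsf A_ig_i}\psi\preceq\rho^\gamma$, and the difference is $O(\eps^{1/2}\rho^{\gamma-1/2})$. With \eqref{T} and \eqref{s3}, this gives \eqref{s4} and \eqref{s5}.

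\emph{Step 4: the commutator.} For dyadic $\rho\ge\eps$, let $R_\rho$ be the restriction of $R$ to $\rho\le d(z,y)<2\rho$. Let $\mathcal Q_{\rho'}$ be the partition of $I\times D$ by dyadic parabolic boxes of side $\rho'$. Approximate $v$ by its values at one point of each box, and telescope from $\rho'=\rho$ down to $\rho'=\eps$. This gives
\[
|R(V_1v)-vRV_1|(z)\preceq\|v\|_{1/2}\big(\eps^{3/2}+\mathcal S(z)\big),\qquad\mathcal S(z)=\sum_\rho\sum_{\eps\le\rho'\le\rho}\rho'^{1/2}\sum_{B'\in\mathcal Q_{\rho'}}|R_\rho(V_1\one_{B'})(z)| .
\]
At most $C(\rho/\rho')^5$ boxes contribute. By Lemma \ref{lem:kernel}, each has $L^2(\Omega)$-norm $O(\eps^2(\rho'/\rho)^5/\rho')$. Hence every moment of $\mathcal S(z)$ is of size $O(\eps^{3/2})$, uniformly in $z$. Minkowski's inequality on cells and a union bound give \eqref{s6}. $\square$

\end{document}
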